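\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Area}{\operatorname{Area}}
\renewcommand{\labelenumi}{(\roman{enumi})}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{problem}{Problem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{mainth}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{convention}{Convention}

\begin{document}

\title{Boundedness problem on Siegel disks of entire functions with finitely many singular values}
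\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a Siegel disk of an entire function with finitely many singular values is a bounded Jordan domain, unless its rotation number satisfies Herman's condition and its boundary contains an asymptotic value or a critical value of unbounded multiplicity. We also characterize the bounded Siegel disks and prove that all of them are Jordan domains. In particular, whatever the rotation number, every Siegel disk in the sine family, and the Siegel disk of $Pe^Q$ at the origin, is bounded by a Jordan curve.
\end{abstract}

\section{Introduction}\label{sec:intro}
The Siegel disks of an entire function are governed by its {\it singular values}, that is, its critical values and finite asymptotic values.

\begin{definition}[Speiser class]
$\cS$ denotes the set of all entire functions, other than the affine ones, with finitely many singular values.
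\end{definition}

This class is closed under iteration. It contains the polynomials, the functions $ae^z+be^{-z}+c$, and Taniguchi's {\it structurally finite} entire functions \cite{Ta}. The latter are the primitives of $Pe^Q$, where $P$ and $Q$ are polynomials. They have finitely many critical points and finitely many transcendental singularities of the inverse.

Throughout, $f\in\cS$ has an invariant Siegel disk $\Delta$ centered at the origin, with rotation number $\alpha$. We denote by $h:\bD\to\Delta$ the conformal map with $h(0)=0$ and $h'(0)>0$, so that $f(h(w))=h(e^{2\pi\ii\alpha}w)$. A cycle of Siegel disks is reduced to this case by passing to the first return map.

For structurally finite $f$, Okuyama's generalized Ma\~n\'e theorem \cite{Ok} places $\partial\Delta$ in the limit set of the orbit of an asymptotic value or of a recurrent critical point. It leaves two older questions open. When is $\Delta$ bounded? If it is, must $\partial\Delta$ be a Jordan curve? For rational maps the second question is the conjecture of Douady and Sullivan \cite{Do}.

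Both questions involve arithmetic. We call $\alpha$ a {\it Herman number} if every analytic circle diffeomorphism with rotation number $\alpha$ is analytically linearizable. Diophantine numbers are Herman numbers, and Herman numbers form a proper subset of the Brjuno numbers \cite{Yo2}.

\begin{theorem}[Ghys \cite{Gh}, Herman \cite{He}; see \cite{Yo2}]\label{th:ghys}
If $\alpha$ is a Herman number and $\Delta$ is a bounded Jordan domain, then $\partial\Delta$ contains a critical point.
\end{theorem}

Herman \cite{He} also showed that the Siegel disks of exponential maps with Diophantine rotation number are unbounded. Their boundaries are not locally connected \cite{BD} and contain the asymptotic value \cite{Re1}. See \cite{Re2,BF} for related results. In the opposite direction there is the following theorem.

\begin{theorem}[Zakeri \cite{Za}]\label{th:zakeri}
If $f=Pe^Q$ and $\alpha$ is of bounded type, then $\partial\Delta$ is a quasicircle in $\bC$.
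\end{theorem}

The other results of this kind that we know of for transcendental functions also concern particular families and restricted classes of rotation numbers \cite{Ge,Zh1,CE,YZZ}. For polynomials, $\Delta$ is known to be a Jordan domain when the partial quotients of $\alpha$ satisfy $\log a_n=O(\sqrt n)$ \cite{PZ,Zh2,Zh3}, and in degree two when $\alpha$ is of high type \cite{SY,Che}. The full quadratic case is announced in \cite{Lim}, and the general polynomial case is stated as a conjecture in \cite{DLZ}. Some global hypothesis is needed, since a relatively compact Siegel disk of a holomorphic map can be bounded by a pseudo-circle \cite{Ch}.

In this paper we answer both questions in the whole class $\cS$ and for all rotation numbers.

\begin{definition}[regularity]
$\Delta$ is {\it regular} if every $s\in\partial\Delta$ is the center of a disk $U$ such that the degrees of $f$ on the components of $f^{-1}(U)$ meeting $\Delta$ have a finite upper bound.
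\end{definition}

This condition needs to be checked only at the singular values on $\partial\Delta$.

\begin{mainth}\label{main:regular}
The following are equivalent:
\begin{enumerate}
\item $\Delta$ is regular;
\item $\Delta$ is bounded;
\item $\Delta$ is a bounded Jordan domain.
\end{enumerate}
\end{mainth}

\begin{mainth}\label{main:herman}
If $\alpha$ is not a Herman number, then $\Delta$ is a bounded Jordan domain and $f$ is univalent on a neighborhood of $\overline\Delta$.
\end{mainth}

\begin{corollary}\label{cor:tri}
Exactly one of the following holds:
\begin{enumerate}
\item $\alpha$ is not a Herman number, and $\Delta$ is a bounded Jordan domain with no critical point on its boundary;
\item $\alpha$ is a Herman number, and $\Delta$ is a bounded Jordan domain with a critical point on its boundary;
\item $\alpha$ is a Herman number, $\Delta$ is unbounded, and $\partial\Delta$ contains an asymptotic value or a common image of critical points of arbitrarily high multiplicity.
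\end{enumerate}
\end{corollary}

\begin{corollary}\label{cor:examples}
The following hold for every rotation number.
\begin{enumerate}
\item If $f$ is structurally finite, then $\Delta$ is a bounded Jordan domain unless there is a transcendental singularity of $f^{-1}$ over a point of $\partial\Delta$ all of whose tracts meet $\Delta$.
\item A Siegel disk of $Pe^Q$ centered at the origin is a bounded Jordan domain.
\item Every periodic Siegel disk of $ae^z+be^{-z}+c$ with $ab\ne0$, in particular of $\lambda\sin z$, is a bounded Jordan domain.
\end{enumerate}
\end{corollary}

The proofs apply to polynomials as well. They do not apply to maps with poles, and they do not describe $\partial\Delta$ in the unbounded case. For instance, we leave the following open.

\begin{problem}
Is $\infty$ accessible from every unbounded Siegel disk of a structurally finite entire function?
\end{problem}

In Section \ref{sec:domains} we construct decreasing domains around $\Delta$ on which $f$ is close to a rotation, and we state a priori bounds for them. In Section \ref{sec:levels} we compare consecutive domains and estimate the radial segments of $\Delta$. Section \ref{sec:contraction} treats the part of $\Delta$ where the comparison with a rotation fails; it is the only place where regularity is used. The Main Theorems are proved in Section \ref{sec:proof}, and the a priori bounds in Section \ref{sec:bounds}.

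Our domains play the role of Yoccoz's renormalizations \cite{Yo1}. The pseudo-Siegel disks of \cite{DL,DLZ} are a different construction with the same purpose, and we do not use their bounds. Following the loss of conformal radius along nested domains is an idea of Buff and Ch\'eritat \cite{BC}. Section \ref{sec:levels}, including the way Herman's condition enters, follows the picture established for high type quadratic polynomials in \cite{SY,Che}.

\section{Approximate rotation domains}\label{sec:domains}

\begin{convention}
The letters $C$ and $c$ denote positive constants. They may depend on $f$ and change from line to line, but they do not depend on indices, points or radii. We write $A\asymp B$ if $cB\le A\le CB$. Hyperbolic metrics have curvature $-1$. By {\it Koebe} we mean the distortion theorem and its usual consequences: the hyperbolic density $\rho$ of a simply connected domain $\Omega$ is comparable to $1/\dist(\cdot,\partial\Omega)$, and $\log\rho$ is uniformly Lipschitz in the hyperbolic metric.
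\end{convention}

Let $q_n$ be the denominators of the convergents of $\alpha$. Let $\langle k\rangle\in(-\frac12,\frac12)$ be $k\alpha$ modulo $1$, and let $\|k\alpha\|=|\langle k\rangle|$. We recall that $q_{n+2}\ge2q_n$ and that
\[
 \frac1{2q_n}<\|q_{n-1}\alpha\|<\frac1{q_n},\qquad \|k\alpha\|\ge\|q_{n-1}\alpha\|\quad(0<k<q_n).
\]

Let $S$ be the set of singular values of $f$. Fix $R_0>8h'(0)$ so large that $S\subset\bD_{R_0/4}$ and that either $\Delta\subset\bD_{R_0}$ or
\begin{equation}\label{eq:EL}
 |zf'(z)/f(z)|\ge100\quad\text{whenever }|f(z)|\ge R_0/4.
\end{equation}
For transcendental $f$, \eqref{eq:EL} holds for large $R_0$ by \cite[Lemma 1]{EL}.

Next fix a nonempty closed set $\cK\subset\{|z|\ge3R_0\}$ of escaping points such that $f(\cK)\subset\cK$ and all components of $\cK$ are unbounded. For a polynomial, take $\{|z|\ge R\}$ with $R$ large. For transcendental $f$, take the level $A_R(f)$ of the fast escaping set, which has these properties by \cite[Theorem 1.1]{RS}.

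The sets $\cK_N=f^{-N}(\cK)$ increase with $N$ and are forward invariant. By Montel's theorem they accumulate at every point of the Julia set. Let $\Omega_N$ be the component of $\bC-\cK_N$ containing $\Delta$. It is simply connected, $\Omega_{N+1}\subset\Omega_N$, and $\Omega_{N+1}$ is a component of $f^{-1}(\Omega_N)$. The kernel of $(\Omega_N)$ is $\Delta$. Hence the Riemann maps $\phi_N:\Omega_N\to\bD$, normalized by $\phi_N(0)=0$ and $\phi_N'(0)>0$, converge to $h^{-1}$ locally uniformly on $\Delta$.

We use the coordinate
\[
 \zeta_N=\frac1{2\pi\ii}\log\phi_N\in\bH/\bZ,\qquad y_N=\im\zeta_N .
\]
Thus $2\pi y_N$ is the Green function of $\Omega_N$ with pole at $0$. Let $\rho_N$, $d_N$ and $\Area_N$ be the hyperbolic density, distance and area of $\Omega_N$. We have $\rho_N\le|d\zeta_N|/y_N$, and the two sides are comparable where $y_N\le1$. By the Schwarz lemma,
\begin{equation}\label{eq:mono}
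 y_{N+1}\le y_N,\quad y_{N+1}\le y_N\circ f,\quad \rho_N\le\rho_{N+1},\quad f^*\rho_N\le\rho_{N+1}.
\end{equation}

Put $\delta_N=\frac1{2\pi}\log(\phi_{N+1}'(0)/\phi_N'(0))$. Then $\sum\delta_N<\infty$. Also $\delta_N>0$. Otherwise $\Omega_N=\Omega_{N+1}=\Delta$, so $\Delta=f^N(\Omega_N)$ would contain all but finitely many points of $\Omega_0$, against the choice of $R_0$.

\begin{lemma}[near rotation]\label{lem:rot}
There are absolute constants $K\ge1$ and $\epsilon_0>0$, with $K\sqrt{\epsilon_0}\le1/100$, such that the following holds. Let $q=q_n\ge10$ and suppose that $\delta:=\delta_N\le\epsilon_0q^{-2}$. In the coordinate $\zeta=\zeta_N$, $f$ has a lift $\tilde f$ whose iterates
\[
 \tilde f^k(\zeta)=\zeta+k\alpha+e_k(\zeta)\qquad(0\le k\le q)
\]
are defined for $y=\im\zeta\ge K\sqrt\delta$. Each $e_k$ is $1$-periodic and tends to $0$ as $y\to\infty$. With $D_k=\langle k\rangle+e_k$, we have:
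\begin{enumerate}
\item[\rm(a)] $|e_k'|\le C\delta(q+1/y)/y\le10^{-3}$ and $|\im e_k|\le10^{-3}\min(y,1/q)$;
\item[\rm(b)] $|e_k|\le\frac1{10}\max(\|k\alpha\|,\|q_{n-1}\alpha\|)$;
\item[\rm(c)] the real parts of the points $\tilde f^j(\zeta)$, $0\le j<q$, leave no gap longer than $3/q$ in $\bR/\bZ$, and $|D_k(\tilde f^j(\zeta))-D_k(\zeta)|\le10^{-3}|D_k(\zeta)|$;
\item[\rm(d)] $|e_q|\le C\delta/y$ if $y\ge2/q$.
\end{enumerate}
In particular, $f^k$ is injective on $\{y_N\ge K\sqrt\delta\}$.
\end{lemma}

\begin{proof}
All constants in this proof are absolute. We choose $K$ large and then $\epsilon_0$ small.

{\bfseries (One step)} The function $u_1=y_N-y_{N+1}$ is positive and harmonic on $\Omega_{N+1}$, with $u_1(0)=\delta$. By Harnack's inequality, $u_1\le C\sqrt\delta$ on $\{y_{N+1}=\sqrt\delta\}$. So for some $y_0=C\sqrt\delta$, the disk $\{y_N>y_0\}$ lies in $\{y_{N+1}>\sqrt\delta\}$.

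The function $u_2=y_N\circ f-y_{N+1}$ is nonnegative and superharmonic, with $u_2(0)=\delta$. If $a\ne0$ is a zero of $f$ in $\Omega_{N+1}$, then $2\pi u_2$ dominates the Green function with pole $a$, so $y_{N+1}(a)\le\delta$. Thus $u_2$ is harmonic on $\{y_N>y_0\}$. There $f$ lifts to $\tilde f(\zeta)=\zeta+\alpha+e(\zeta)$, with $\im e=u_2-u_1$. Putting $u=u_1+u_2$, we get
\begin{equation}\label{eq:step}
 |\im e|\le u,\qquad |e'|\le2u/y\qquad(y\ge2y_0).
\end{equation}
On $\{y>y_0\}$, $u$ is the Poisson integral of a periodic measure of mass $2\delta$ per period. Hence
\begin{equation}\label{eq:poisson}
 \sum_ju(\zeta_j)\le C\delta(q+1/y)
\end{equation}
for any points $\zeta_j$ with heights in $[y,20y]$, $y\ge2y_0$, whose real parts are $\frac1{3q}$-separated in $\bR/\bZ$.

{\bfseries (Descent)} Put $\beta=\|q_{n-1}\alpha\|$. Call $t$ {\it good} if on $\{y\ge t\}$ the maps $\tilde f^k$, $k\le q$, are defined and satisfy (b) and $|\im e_k|\le y/100$. Large $t$ are good. Assuming that $t\ge K\sqrt\delta/2$ is good, we show that (a) holds for $y\ge t/8$ and that $t/2$ is good.

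Let $\zeta_0,\dots,\zeta_{q-1}$ be an orbit starting at height at least $2t$. Modulo $1$ we have $\zeta_{j+k}-\zeta_j=D_k(\zeta_j)$, so by (b) the real parts are $0.9\beta$-separated. Now visit these points in the cyclic order $j\mapsto j+q_{n-1}\bmod q$. Each step is a value of $D_{q_{n-1}}$ or of $-D_{q-q_{n-1}}$. By (b), the real parts of all steps have the sign of $\langle q_{n-1}\rangle$ and modulus at most $2.2\beta$. Since the cycle closes up, there is no gap longer than $3/q$.

Let $\zeta$ have height $y\ge t/8$, and let $I$ be the vertical segment from $\zeta$ to $\zeta^*=\zeta+15\ii y$. By \eqref{eq:step} and \eqref{eq:poisson}, $|\im e_k(\zeta^*)|\le C\delta(q+1/y)\le y/100$. Suppose that $|e_j'|\le10^{-3}$ on $I$ for all $j<k$. Then $\tilde f^j(I)$ is within $y/50$ of the vertical segment of length $15y$ below $\tilde f^j(\zeta^*)$. So it lies above the height $0.9y$, and $u\le Cu(\tilde f^j(\zeta^*))$ on it. Summing \eqref{eq:step} over $j<k$ gives (a) for $k$ on $I$. By induction on $k$, (a) holds for $y\ge t/8$. We also see that the orbit of $\zeta$ leaves no gap longer than $Cy+3/q$.

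Let $y\ge t/2$. The identity
\[
 D_k(\tilde f^j(\zeta))=\tilde f^j(\zeta+D_k(\zeta))-\tilde f^j(\zeta)
\]
and (a) give the inequality in (c). Suppose first that $y\ge1/q$. Each point of the horizontal line through $\zeta$ is within $Cy$ of the orbit of $\zeta$ modulo $1$, and $|D_k'|\le C\delta q/y$ above the height $y/2$. The mean of $D_k$ on this line is $\langle k\rangle$. Therefore
\[
 |e_k(\zeta)|\le10^{-3}|D_k(\zeta)|+C\delta q,
\]
which gives (b) with $\frac1{50}$ in place of $\frac1{10}$. If $y<1/q$, we integrate (a) vertically up to the height $1/q$. This adds at most $C\delta/y\le\beta/50$. So $t/2$ is good.

This proves (a), (b) and (c). For (d), repeat the last estimate with $k=q$. The gaps are now known to be at most $3/q$, and $10^{-3}$ can be replaced by $C\delta q/y$.
\end{proof}

\begin{definition}[levels]
Let $N_n$ be the least $N$ with $\delta_N\le\epsilon_0q_n^{-2}$. The {\it coordinate}, {\it height} and {\it metric of level} $n$ on $\Omega_{N_n}-\{0\}$ are
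\[
 Z_n=q_n\zeta_{N_n},\qquad Y_n=\im Z_n,\qquad \sigma_n=\frac{|dZ_n|}{\min(Y_n,1)}.
\]
We regard $V_n=q_nD_{q_n}$ as a function of $Z_n$ on $\{Y_n\ge1/100\}$, and we put $v_n(Y)=\max_{\im Z=Y}|V_n(Z)|$.
\end{definition}

The sequence $N_n$ is nondecreasing and tends to $\infty$. We consider only levels $n\ge n_0$, with $n_0$ large. Diameters of arcs in $Z_n$ or $\sigma_n$ are measured after lifting to $\bH$.

The function $V_n$ is the displacement of the return map $f^{q_n}$. The next theorem, proved in Section \ref{sec:bounds}, says that level $n$ is reached at the natural time and that the return map is then definitely different from the identity.

\begin{theorem}[a priori bounds]\label{th:bounds}
For $n\ge n_0$ we have $N_n\asymp q_n$ and $v_n(1)\ge c$.
\end{theorem}

The function $v_n$ is nonincreasing and at most $2$, and $\log v_n$ is convex. So Theorem \ref{th:bounds} gives
\begin{equation}\label{eq:doubling}
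 v_n(Y+1)\ge c\,v_n(Y),\qquad v_n(Y)\ge ce^{-CY}\qquad(Y\ge1).
\end{equation}

The following count is used in Sections \ref{sec:contraction} and \ref{sec:bounds}.

\begin{lemma}[area]\label{lem:area}
Let $W\subset\Omega_N$ be measurable, and let $I$ be a set of integers in $[N,L]$. Suppose that $(z,k)\mapsto f^k(z)$ maps $W\times I$ into a set $W'\subset\Omega_0$ and is at most $\nu$-to-one. Then
\[
 |I|\Area_N(W)\le\nu\bigl(\Area_0(W')+2\pi L|S|\bigr).
\]
\end{lemma}

\begin{proof}
Let $P=\Omega_0\cap\bigcup_{j<L}f^j(S)$, and let $\tau$ be the hyperbolic density of $\Omega_0-P$. For $k\in I$, $f^k$ is a covering over $\Omega_0-P$. A component of $f^{-k}(\Omega_0-P)$ that meets $W$ avoids $\cK_N$, so it lies in $\Omega_N$. Hence $\rho_N\le(f^k)^*\tau$ almost everywhere on $W$.

Since $\tau\ge\rho_0$, it remains to check the Gauss--Bonnet inequality $\int_{\Omega_0}(\tau^2-\rho_0^2)\le2\pi|P|$. Identify $\Omega_0$ with $\bD$. The function $\log(\tau/\rho_0)$ is nonnegative and tends to $0$ at the unit circle. Its Laplacian is $\tau^2-\rho_0^2$ minus a mass $2\pi$ at each point of $P$. If the inequality failed, its mean over $\{|z|=s\}$ would be strictly increasing for $s$ near $1$, which is impossible.
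\end{proof}

\section{Change of level}\label{sec:levels}
For $0<r<1$, let
\[
 m_n(r)=\min_{|w|=r}Y_n(h(w)).
\]
This is a continuous decreasing function of $r$, and $m_n(r)\ge\frac{q_n}{2\pi}\log\frac1r$. Put $H=100$ and
\[
 r_n=\sup\{r<1;\ m_i(r)\ge H\text{ for all }i\ge n\}.
\]
Then $r_n$ is nondecreasing and tends to $1$. The first proposition says that the motion of the lowest point controls all radial segments.

\begin{proposition}\label{prop:radial}
If $0<r'<r<1$ and $r\le r_n$, then for every $|w|=1$ the arc $h([r',r]w)$ has $Z_n$-diameter at most $C(1+m_n(r')-m_n(r))$. Moreover, the arcs $h([r_n,r_{n+1})w)$ have $Z_{n+1}$-diameter at most $C$.
\end{proposition}

\begin{proposition}\label{prop:high}
If $\alpha$ is not a Herman number, then $r_n=1$ for all large $n$.
\end{proposition}

The rest of this section proves these propositions. For $n<m$, the inclusion $\Omega_{N_m}\subset\Omega_{N_n}$ lifts to a univalent map $\chi_{n,m}:\bH\to\bH$ with $Z_n=\chi_{n,m}(Z_m)$.

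\begin{lemma}\label{lem:chi}
At a point of height $Y$ we have $|\chi_{n,m}'|\le\max(40/Y,\,8q_n/q_m)$. Consequently $\sigma_n\le40\sigma_m$. If $a=q_{n+1}/q_n$, then $|\chi_{n,n+1}'-1/a|\le C/Y$.
\end{lemma}

\begin{proof}
Write $\chi=\chi_{n,m}$, $Z_0=\chi(Z)$ and $s=Y|\chi'(Z)|/4$. By Koebe, $\chi(\bH)$ contains the disk of radius $s$ about $Z_0$. By the Schwarz lemma, $\im Z_0\ge4s$.

Suppose that $s\ge10$, and put $Z_1=Z_0-\ii s/2$. By Lemma \ref{lem:rot}, every point of the circle $\{Y_n=\im Z_1\}$ has an iterate within $4$ of $Z_1$, so it is not in $\cK_{N_m}$. This circle therefore lies in $\Omega_{N_m}$, and so does the disk it bounds. Comparing Green functions, we get $Y/q_m\ge s/(2q_n)$. This proves the first inequality. It gives $\sigma_n\le40\sigma_m$ where $Y_n\ge1$, and the Schwarz lemma gives $\sigma_n\le\sigma_m$ where $Y_n\le1$.

Let $m=n+1$. For $Y\le2a$, the last assertion follows from the first. For $Y\ge2a$, consider the harmonic function $u=Y_n-Y_{n+1}/a$, whose gradient has modulus $|\chi'-1/a|$. Apply Lemma \ref{lem:rot} with $q=q_n$ at both times $N_n$ and $N_{n+1}$. Along an orbit of length $q_n$ starting on $\{Y_{n+1}=a\}$, $u$ changes by at most $1$, and this orbit leaves no gap longer than $3a$ in $Z_{n+1}$. Near that line we have $|\nabla u|\le C/a$. So $u$ has bounded oscillation on the line, and hence on $\{Y_{n+1}\ge a\}$. Thus $|\nabla u|\le C/(Y-a)$.
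\end{proof}

For a pair of consecutive levels $n$, $n+1$, we write $a=q_{n+1}/q_n$, $\chi=\chi_{n,n+1}$ and
\[
 \mu(Y)=\min_{\im Z=Y}\im\chi(Z),\qquad \Lambda(Y)=\max_{\im Z=Y}|\chi'(Z)|.
\]
By the minimum principle for $u$ above, $\mu(Y)-Y/a$ is nonnegative and nondecreasing.

\begin{lemma}\label{lem:star}
\begin{enumerate}
\item If $2\le b\le b'\le a$ and $\mu(b)\ge11$, then
\[
 \int_b^{b'}\Lambda(Y)\,dY\le C(1+\mu(b')-\mu(b)).
\]
\item For $Y\ge2$ we have $\mu(Y)\ge Y/a+c\log\min(Y,a)-C$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:speed}
 \Lambda(Y)\asymp v_n(\mu(Y))\qquad\text{if }Y\ge2\text{ and }\mu(Y)\ge11.
\end{equation}
By Lemma \ref{lem:rot}(b), $f^{q_n}$ moves points by between $0.45$ and $1.1$ in the coordinate $Z_{n+1}$. In the coordinate $Z_n$ it moves them by $V_n$. By Koebe, $|\chi'|\asymp|V_n\circ\chi|$ on the line of height $Y$. The image $\Gamma$ of this line lies above the height $\mu=\mu(Y)$, so $\Lambda(Y)\le Cv_n(\mu)$.

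Conversely, let $B$ be the disk of radius $10$ about a lowest point $Z^*$ of $\Gamma$. By \eqref{eq:doubling}, $|V_n|\le Cv_n(\mu)$ on $B$. By Lemma \ref{lem:rot}(c), $|V_n|\ge v_n(\mu)/2$ at some point within $4$ of $Z^*$. The curve $\Gamma$ joins $Z^*$ to $\partial B$, so its harmonic measure in $B$, seen from that point, is at least $c$. Since $|V_n|\le C\Lambda(Y)$ on $\Gamma$, the two-constants theorem gives $\Lambda(Y)\ge cv_n(\mu)$. This proves \eqref{eq:speed}.

(i) Divide $[b,b']$ into at most $1+\mu(b')-\mu(b)$ intervals on each of which $\mu$ varies by at most $1$. On such an interval, with right end $Y$, $\Lambda$ is comparable to $\Lambda(Y)$ by \eqref{eq:speed} and \eqref{eq:doubling}. So its integral is at most $CY\Lambda(Y)$, which is bounded by Lemma \ref{lem:chi}.

(ii) Let $2\le Y\le a$, and let $Y'\ge Y$ be least with $\mu(Y')\ge11$. Then $Y'\le11a$. By \eqref{eq:doubling}, \eqref{eq:speed} and Lemma \ref{lem:chi},
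\[
 ce^{-C\max(\mu(Y),11)}\le\Lambda(Y')\le C/Y.
\]
This is (ii) for $Y\le a$. The remaining case follows because $\mu(Y)-Y/a$ is nonnegative and nondecreasing.
\end{proof}

Since $m_n(r)\ge\mu(m_{n+1}(r))$, we obtain, with $a=q_{n+1}/q_n$,
\begin{equation}\label{eq:lowest}
 m_n(r)\ge\frac{m_{n+1}(r)}a+c\log\min(m_{n+1}(r),a)-C\qquad\text{if }m_{n+1}(r)\ge2.
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:radial}]
For $i\ge n$, let $L_i=m_i(r')-m_i(r)$, and let $U_i$ be the supremum of the $Z_i$-diameters of the arcs $h([r',r]w)$. Both $L_i/q_i$ and $U_i/q_i$ tend to $\frac1{2\pi}\log(r/r')$. So $U_i\le2L_i$ for large $i$, and $\kappa=\sup_{i\ge n}U_i/(1+L_i)$ is finite. We must bound $\kappa$.

Fix $i$, and use the notation $a,\chi,\mu,\Lambda$ for the levels $i$, $i+1$. Put
\[
 b=m_{i+1}(r),\quad b'=m_{i+1}(r'),\quad b''=\max(b,\min(b',a)),\quad J_i=\int_b^{b''}\Lambda.
\]
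Take a point of the invariant curve $h(\{|w|=r\})$ with $Y_{i+1}=b$. Its orbit passes within $4$ of a point where $\mu(b)$ is attained, and $|\chi'|\le8$ there. So $m_i(r)\le\mu(b)+32$, and in particular $\mu(b)\ge11$. Also $m_i(r')\ge\mu(b')$. By the monotonicity of $\mu(Y)-Y/a$ and Lemma \ref{lem:star}(i),
\begin{equation}\label{eq:L}
 L_i\ge L_{i+1}/a+cJ_i-C.
\end{equation}

For the upper bound, let $U=U_{i+1}$ and $\Lambda_1(Y)=\max_{\im Z=Y}|\chi'-1/a|$. This function is nonincreasing. Two points of one arc lie above the height $b$ and within $U$ of each other. Join them by going up by $2U$ from the lower one, then horizontally, then down. Integrating $\chi'-1/a$ along this path gives
\[
 U_i\le\frac Ua+5\int_b^{b+U}\Lambda_1\le\frac Ua+5J_i+5+C\log^+\frac{b+U}{b''},
\]
where we used $\Lambda_1\le\Lambda+1/a$ below $b''$ and $\Lambda_1\le C/Y$ above it. If $b''=b'$, the last fraction is at most $1+\kappa$. Otherwise $b''\ge\max(a,b)$, and the fraction is at most $1+U/a\le(1+\kappa)(2+L_{i+1}/a)$. Thus
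\begin{equation}\label{eq:U}
 U_i\le U_{i+1}/a+5J_i+C\log(2+\kappa)+C\log(2+L_{i+1}/a).
\end{equation}

Now fix $l\ge n$ and put $t_i=q_l/q_i$ for $i\ge l$. Both $\sum t_i$ and $\sum t_i\log(1/t_i)$ are bounded. Multiply \eqref{eq:L} by $t_i$ and sum over $l\le i<I$:
\[
 t_IL_I+c\sum_{l\le i<I}t_iJ_i\le L_l+C.
\]
In particular, $L_{i+1}q_i/q_{i+1}\le(L_l+C)/t_i$. Sum \eqref{eq:U} in the same way, with $I$ so large that $U_I\le2L_I$. We get
\[
 U_l\le C(1+L_l)+C\log(2+\kappa).
\]
Hence $\kappa\le C+C\log(2+\kappa)$, so $\kappa\le C$.

Finally, if $r_n<r_{n+1}$, then $m_n(r_n)=H$, and \eqref{eq:lowest} shows that $m_{n+1}(r_n)\le C$. The second assertion therefore follows from the first one at level $n+1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:high}]
We use Yoccoz's description of Herman numbers \cite[\S2.5]{Yo2}. Let $\alpha_0$ be the fractional part of $\alpha$, and let $\alpha_{i+1}$ be that of $1/\alpha_i$. Put $\beta_i=\alpha_0\cdots\alpha_i$, so that $\frac12<q_i\beta_{i-1}<1$. Define
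\[
 B_i=\sum_{j\ge i}\frac{\beta_{j-1}}{\beta_{i-1}}\log\frac1{\alpha_j},\qquad
 g_i(t)=\begin{cases}e^t&(t\le\log\alpha_i^{-1}),\\ \alpha_i^{-1}(t-\log\alpha_i^{-1}+1)&(t\ge\log\alpha_i^{-1}).\end{cases}
\]
Then $\alpha$ is a Herman number if and only if for every $n$ there is $m\ge n$ with $g_{m-1}\circ\cdots\circ g_n(0)\ge B_m$.

So in our case there is $n_1$ such that the sequence given by $t_{n_1}=0$ and $t_{i+1}=g_i(t_i)$ satisfies $t_i<B_i$ for all $i\ge n_1$. Since $g_i(t)\ge t+1$, we have $t_i\to\infty$.

We claim that $\beta_{i-1}t_i\to0$. If the $B_i$ are finite, this holds because $\beta_{i-1}B_i\to0$. Otherwise it follows from
\[
 \beta_it_{i+1}\le\max\bigl(\beta_{i-1}t_i-\beta_{i-1}\log\alpha_i^{-1},\,0\bigr)+\beta_{i-1}.
\]
Indeed, $\sum\beta_{i-1}\log\alpha_i^{-1}=\infty$ and $\sum\beta_i<\infty$, so the maximum equals $0$ infinitely often.

Fix $r<1$ and put $\hat m_i=m_i(r)/(q_i\beta_{i-1})$. By the definition of $g_i$ and by \eqref{eq:lowest}, there is $c_1\in(0,1]$ such that, whenever $\hat m_{i+1}\ge4$,
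\begin{align*}
 t_i&\le\alpha_it_{i+1}+\log\min(t_{i+1},\alpha_i^{-1}),\\
 \hat m_i&\ge\alpha_i\hat m_{i+1}+c_1\log\min(\hat m_{i+1},\alpha_i^{-1})-C.
\end{align*}
Put $E_i=c_1t_i-\hat m_i$. If $\hat m_{i+1}\ge c_1t_{i+1}/2\ge4$, these inequalities give $E_i\le\alpha_iE_{i+1}+C_1$, with $C_1$ independent of $r$.

Choose $n_2\ge\max(n_0,n_1)$ with $c_1t_{n_2}\ge8C_1+4H$. For large $i$ we have $E_i\le0$, since $\hat m_i\ge\frac{q_i}{2\pi}\log\frac1r$ and $t_i=o(q_i)$. As $\alpha_i\alpha_{i+1}\le1/2$, descending induction gives $E_i\le4C_1$ for all $i\ge n_2$. Hence $m_i(r)\ge c_1t_i/4\ge H$ for $i\ge n_2$. Since $n_2$ does not depend on $r$, we get $r_{n_2}=1$.
\end{proof}

We shall also use the following consequence of Koebe and of Harnack's inequality. Let $n\le m$, and let $A\subset\{Y_m\ge H\}$ be an arc of bounded $Z_m$-diameter. Then $\sigma_n/\sigma_m$ varies by a bounded factor on the convex hull of $A$ in the coordinate $Z_m$. So
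\begin{equation}\label{eq:transfer}
 \operatorname{diam}_{\sigma_n}A\le C\sigma_n(z)/\sigma_m(z)\qquad\text{for every }z\in A.
\end{equation}

\section{Contraction near the boundary}\label{sec:contraction}
In this section we assume that $\Delta$ is regular. Since $S$ is finite, one bound $\nu$ for the degrees serves at all points of $\partial\Delta$. We write $z_k=f^k(z)$.

\begin{proposition}\label{prop:contraction}
There is $\theta<1$ such that $\sigma_n\le C\theta^{m-n}\sigma_m$ on $\Delta-\{0\}$ whenever $n_0\le n\le m$.
\end{proposition}

The first lemma controls the excursions of $\Delta$ toward $\infty$.

\begin{lemma}\label{lem:room}
For every $\epsilon>0$ there is $\eta>0$ with the following property. If $z\in\Delta$, $M\ge1/\eta$ and $2^{-\eta M}\le y_M(z)\le\eta$, then $\rho_0(z)\le\epsilon\rho_M(z)$.
\end{lemma}

\begin{proof}
By Koebe, it suffices to show that $\dist(z,\cK_M)/\dist(z,\cK)$ is small when $\eta$ is small. Let $j\in[0,\infty]$ be the first time with $|z_j|\le R_0$. If $j>0$, then \eqref{eq:EL} holds. So for $1\le i<j$, a path in $\{|w|\ge R_0/4\}$ starting at $z_i$, of length at most $2\pi$ in the metric $|dw|/|w|$, lifts to such a path starting at $z_{i-1}$ that is $100$ times shorter.

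Suppose that $j>M/2$, and let $i=\lfloor M/2\rfloor$. For large $M$, the domain $\Omega_i$ does not contain $\bD_{R_0}$. Being simply connected, it does not contain the circle $\{|w|=|z_i|\}$ either. Lift an arc of this circle from $z_i$ to $\cK_i$. This gives $\dist(z,\cK_M)\le C2^{-M}|z|$. By Koebe, $y_M(z)^2\le C\dist(z,\cK_M)/|z|$. This contradicts $y_M(z)\ge2^{-\eta M}$.

Hence $j\le M/2$. We have $|h^{-1}(z_j)|=|h^{-1}(z)|\ge e^{-2\pi\eta}$ and $|z_j|\le R_0$. So as $\eta\to0$, the distance from $z_j$ to $\partial\Delta$ tends to $0$ uniformly, and so does its distance to $\cK_{M-j}$. If $j=0$, we are done.

Let $j\ge1$. By regularity and compactness, there is a constant $s_0>0$ such that the disk of radius $s_0$ about $z_j$ avoids $0$ and $\cK$, and the component $W$ of its preimage containing $z_{j-1}$ has degree at most $\nu$. The domain $W$ is simply connected and avoids $0$.

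We use a standard property of proper maps of degree at most $\nu$ between simply connected domains: the components of the preimage of a small hyperbolic disk have uniformly small hyperbolic diameter. It gives a constant $s_1<s_0$ such that the disk $B$ of radius $s_1$ about $z_j$ pulls back into $\{|w-z_{j-1}|<|z_{j-1}|/2\}$. The latter disk pulls back univalently along the orbit to $z$, by the first paragraph.

We obtain a simply connected neighborhood $W'$ of $z$, disjoint from $\cK$, such that $f^j:W'\to B$ is proper of degree at most $\nu$. Since $\cK_{M-j}$ comes close to the center of $B$, the set $\cK_M$ comes close to $z$ in the hyperbolic metric of $W'$. Koebe finishes the proof.
\end{proof}

Now fix $r<1$. Let $X=X(r)$ be $2$ plus the supremum of the $\sigma_n$-diameters of the arcs $h([r_n,r]w)$, taken over all $|w|=1$ and all $n\ge n_0$ with $r_n<r$. Only finitely many $n$ occur, so $X<\infty$. The constants below do not depend on $r$.

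Let $z=h(sw)$, where $0<s\le r$ and $|w|=1$. Compare the orbit of $z$ with the orbit of $h(\min(s,r_i)w)$, to which Lemma \ref{lem:rot} applies at level $i$. For $n_0\le i$, $l\le i$ and $0<k<q_l$, we obtain
\begin{equation}\label{eq:orbit}
\begin{gathered}
 Y_i(z)\ge e^{-X},\qquad |Y_i(z_k)-Y_i(z)|\le3X,\\
 \dist\bigl(Z_i(z_k),Z_i(z)+q_i\bZ\bigr)\ge0.4\,q_i/q_l-2X.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:half}
If $n\ge n_0$ and $m\ge n+C\log X$, then $\sigma_n\le\sigma_m/2$ on $h(\overline{\bD}_r)-\{0\}$.
\end{lemma}

\begin{proof}
Suppose that $\sigma_n(z)>\sigma_m(z)/2$. By Lemma \ref{lem:chi}, $\sigma_i(z)\ge\sigma_m(z)/80$ for $n\le i\le m$.

{\bfseries (Step 1)} {\it There is an absolute constant $Y^*$ such that $Y_i(z)\le Y^*$ for $n\le i\le m-C\log X$.}

Put $T=10^9$, and suppose that $Y_i(z)>Y^*$, where $Y^*$ is much larger than $T$. By Lemma \ref{lem:rot}(a) and (d), the points $z_k$, $k\le Tq_i$, have heights within $1$ of $Y_i(z)$. Moreover, the corresponding lifts of $f^k$ have derivative within $1/2$ of $1$ on $\{Y_i\ge Y^*/2\}$.

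By the pigeonhole principle, two of these points are within $2\cdot10^{-4}$ of each other in $Z_i$ modulo $q_i$. Hence some $z_k$ with $0<k\le Tq_i$ is within $4\cdot10^{-4}$ of $z$. On the other hand, by Koebe, $\chi_{i,m}$ maps the disk of radius $\min(Y_m(z),1)/2$ about $Z_m(z)$ over the disk of radius $1/640$ about $Z_i(z)$. So $z_k$ is within $1/2$ of $z$ in $Z_m$ modulo $q_m$. Since $k<q_{i+70}$, this contradicts \eqref{eq:orbit} at level $m$.

We may assume that $q_{n_0}\ge Y^*$. By Theorem \ref{th:bounds}, there is a constant $j_1$ such that $N_{i+j_1}\ge N_i+q_i$ and $q_{i+j_1}>2N_i$ for all $i\ge n_0$.

{\bfseries (Step 2)} {\it If $Y_i(z)\le Y^*$ and $n_0\le l\le i-C\log X$, then}
\[
 \rho_{N_l}(z)\le(1-c)\rho_{N_{i+j_1}}(z).
\]
Write $N=N_l$ and $M=N_{i+j_1}$. Fix $R$ so that a hyperbolic disk of radius $R$ has area $2A$, where $A=\nu^{|S|}(1+4\pi|S|)$. For $0\le k\le2N$, let $B_k$ be the hyperbolic disk of radius $R$ about $z_k$ in $\Omega_{M-k}$. Then $f(B_k)\subset B_{k+1}$. Since $M-k\ge N_i$, the disk $B_k$ lies in the $d_{N_i}$-disk of radius $R$ about $z_k$.

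By enlarging the constant $C$, we can make $q_i/(Xq_{l+j_1})$ as large as we wish. By \eqref{eq:orbit}, the points $z_k$ then have heights at most $Y^*+3X$ at level $i$, and their mutual distances in $Z_i$ are much larger than this. So the $B_k$ are pairwise disjoint.

By \eqref{eq:orbit} and $N_i\ge cq_i$, Lemma \ref{lem:room} applies to each $z_k$ at the time $N_i$, with $\epsilon$ as small as we wish. By Koebe, each $B_k$ has small $d_0$-diameter. In particular $\Area_0(B_k)\le1$. Also, if $B_k$ contains a singular value $s$, then $s\in\partial\Delta$, and $B_k$ lies in the disk given by regularity at $s$.

Therefore $f$ is at most $\nu$-to-one on $B_k$ if $B_{k+1}$ meets $S$. Otherwise $f$ is injective on $B_k$, because $B_{k+1}$ is simply connected. By disjointness, the first case occurs at most $|S|$ times. So $(w,k)\mapsto f^k(w)$ is at most $\nu^{|S|}$-to-one on $B_0\times\{N,\dots,2N\}$.

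Lemma \ref{lem:area} now gives $\Area_N(B_0)\le A$, whereas $\Area_M(B_0)=2A$. So $\rho_N/\rho_M\le1/\sqrt2$ somewhere in $B_0$. A holomorphic self-map of $\bD$ whose hyperbolic derivative is close to $1$ at a point is close to an isometry on bounded sets around that point. Applying this to the inclusion $\Omega_M\subset\Omega_N$ proves the claim.

{\bfseries (Step 3)} Let $j=\lceil C\log X\rceil$ be large enough for Steps 1 and 2, and suppose that $m\ge n+(p+1)j$. Apply Step 2 between the levels $n,n+j,\dots,n+pj$. Since $Y_n(z)\le Y^*\le q_n$, at $z$ we get
\[
 \sigma_n\le C\rho_{N_n}\le C(1-c)^p\rho_{N_{n+pj}}\le C(1-c)^p\sigma_m.
\]
This is a contradiction when $p$ is a sufficiently large constant.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:contraction}]
By Lemmas \ref{lem:half} and \ref{lem:chi}, there is $j\le C\log X$ such that
\begin{equation}\label{eq:iterate}
 \sigma_n\le40\cdot2^{-\lfloor(m-n)/j\rfloor}\sigma_m\qquad\text{on }h(\overline{\bD}_r)-\{0\}.
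\end{equation}
Divide $h([r_n,r]w)$ at the radii $r_i$, $i>n$. By Proposition \ref{prop:radial}, the piece starting at $r_i$ has bounded $Z_{i+1}$-diameter, and it lies in $\{Y_{i+1}\ge H\}$. By \eqref{eq:transfer} and \eqref{eq:iterate}, its $\sigma_n$-diameter is at most $C2^{-(i-n)/j}$.

Summing over $i$ gives $X\le2+C\log X$. Hence $X$, and with it $j$, is bounded independently of $r$. Letting $r\to1$ in \eqref{eq:iterate} completes the proof.
\end{proof}

\section{Proof of Main Theorems}\label{sec:proof}
\begin{lemma}\label{lem:jordan}
Suppose that there are $n$ and $\theta<1$ such that $\sigma_n\le C\theta^{m}\sigma_m$ on $\Delta-\{0\}$ for all $m\ge n$. Then $\Delta$ is a bounded Jordan domain.
\end{lemma}

\begin{proof}
We claim that for all large $m$ there is $s_m<1$ such that every arc $h([s_m,1)w)$, $|w|=1$, has $\sigma_n$-diameter at most $C\theta^m$.

If $r_i<1$ for all $i$, take $s_m=r_m$. Divide the arc at the radii $r_i$, and apply Proposition \ref{prop:radial} and \eqref{eq:transfer} to each piece.

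Otherwise $r_m=1$ for all large $m$. The function $r\mapsto m_m(r)$ is decreasing and positive, so it varies by at most $1$ on some interval $[s_m,1)$. By Proposition \ref{prop:radial}, the arcs have bounded $Z_m$-diameter, and \eqref{eq:transfer} applies. This proves the claim.

The metric $\sigma_n$ dominates the complete metric $\rho_{N_n}$. So $h(rw)$ converges in $\Omega_{N_n}$ as $r\to1$, uniformly in $w$. Thus $h$ extends to a continuous map $\overline\bD\to\bC$.

Suppose that $h(\omega w)=h(w)$ for some $|w|=|\omega|=1$. Applying the iterates of $f$, we get the same identity on a dense subset of the unit circle, and hence on $\overline\bD$. Since $h$ is injective on $\bD$, it follows that $\omega=1$. So $h$ is injective on the circle.
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{main:regular}]
Proposition \ref{prop:contraction} and Lemma \ref{lem:jordan} show that (i) implies (iii). Clearly (iii) implies (ii).

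Suppose that $\Delta$ is bounded, and let $s\in\partial\Delta$. Then $s$ has finitely many preimages in the compact set $\overline\Delta$. If $U$ is a sufficiently small disk about $s$, the only components of $f^{-1}(U)$ meeting $\Delta$ are small neighborhoods of these preimages. So (ii) implies (i).
\end{proof}

\begin{proof}[Proof of Main Theorem \ref{main:herman}]
By Proposition \ref{prop:high}, there is $n$ such that $Y_m\ge H$ on $\Delta$ for all $m\ge n$. Lemma \ref{lem:chi} then gives $\sigma_m\le\sigma_{m+8}/2$ on $\Delta-\{0\}$, so Lemma \ref{lem:jordan} applies. Moreover, $\overline\Delta$ lies in the disk $\{Y_n>1\}$, on which $f$ is univalent by Lemma \ref{lem:rot}.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:tri} and \ref{cor:examples}]
Suppose that $\Delta$ is unbounded. By Main Theorem \ref{main:regular}, regularity fails at some $s\in S\cap\partial\Delta$. Let $U$ be a small disk about $s$. Each component of $f^{-1}(U)$ is either a logarithmic tract over $s$, or is mapped with degree equal to the local degree of $f$ at the unique preimage of $s$ that it contains. So $s$ is an asymptotic value or the image of critical points of arbitrarily high multiplicity. Together with Main Theorem \ref{main:herman} and Theorem \ref{th:ghys}, this gives Corollary \ref{cor:tri}.

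If $f$ is structurally finite, it has finitely many critical points and finitely many tracts over $U$. So one nested family of tracts over $s$ meets $\Delta$ for all small $U$. This is Corollary \ref{cor:examples}(i).

The function $Pe^Q$ is structurally finite and has no finite asymptotic value other than $0$, which is not on $\partial\Delta$. This gives (ii). Each iterate of $ae^z+be^{-z}+c$ has bounded local degrees and no finite asymptotic value, which gives (iii).
\end{proof}

\section{Proof of the a priori bounds}\label{sec:bounds}
We now prove Theorem \ref{th:bounds}. From the preceding sections we use only Lemmas \ref{lem:rot} and \ref{lem:area}. The starting point is that a loss of conformal radius is always caused by a failure of injectivity.

\begin{lemma}\label{lem:pair}
For all large $N$ there are distinct points $z,z'\in\Omega_{N+1}$ such that
\[
 f(z)=f(z'),\qquad d_{N+1}(z,z')\le C,\qquad y_{N+1}(z)\ge c\sqrt{\delta_N}.
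\]
\end{lemma}

\begin{proof}
The map $g=\phi_N\circ f\circ\phi_{N+1}^{-1}:\bD\to\bD$ is a covering over the complement of at most $|S|$ singular values. Let $\psi$ be its inverse branch fixing $0$, and let $\bD_{1-\eta}$ be the largest disk to which $\psi$ extends. We have $\eta>0$, because $|\psi'(0)|=e^{2\pi\delta_N}>1$. Also $\eta\to0$ as $N\to\infty$, because $g$ tends to a rotation. There is a singular value $s$ with $|s|=1-\eta$ across which $\psi$ does not extend.

The branch $\psi$ extends to $\bD$ minus at most $|S|$ radial slits, each of length at most $\eta$ and ending on the unit circle. These slits have harmonic measure $O(\eta)$ from $0$, and $\log(1/|w|)=O(\eta)$ on them. So the slit disk has conformal radius at least $1-C\eta^2$. By the Schwarz lemma, $\delta_N\le C\eta^2$.

Let $t$ be a large constant. Choose a hyperbolic circle $\gamma$ about $s$, with radius in $[t,t+1]$, at hyperbolic distance at least $c$ from all singular values. Let $w$ be its point on $[0,s]$. The function $\log|\psi(\xi)/\xi|$ is nonnegative and harmonic on $\bD_{1-\eta}$, and its value at $0$ is $O(\eta^2)$. Harnack's inequality therefore gives $\log(1/|\psi(w)|)\ge\eta$.

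Lift $\gamma$ by $g$, starting from $\psi(w)$. The lift has bounded hyperbolic length, by the Schwarz lemma for the local inverse branches. If it were closed, $g$ would map its interior conformally onto the interior of $\gamma$, and $\psi$ would extend across $s$. So its endpoints are distinct, and they give $z$ and $z'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:bounds}]
{\bfseries (Upper bound for $N_n$)} Put $p=q_n$, $q=q_{n+1}$, $a=q/p$, $N=N_n$ and $M=N_{n+1}$. It suffices to show that $M-N\le Cq$. We may assume that $M>N$. Put $F=f^p$ and $T=\lceil(M-N)/p\rceil$.

Since $\delta_{M-1}>\epsilon_0q^{-2}$, Lemma \ref{lem:pair} gives $z\ne z'$ with $F(z)=F(z')$ and $y_M(z)\ge c/q$. They cannot both lie in $\{y_M\ge1/q\}$, where $f$ is injective. So both are at bounded $d_M$-distance from a point $w$ of the circle $\Gamma=\{y_M=1/q\}$. Let $R_j=\dist(w,\partial\Omega_j)$. By Lemma \ref{lem:rot} and Koebe,
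\[
 |F'(w)|\asymp1,\qquad d_M(w,F(w))\le C,\qquad |z-w|+|z'-w|\le CR_M.
\]

Suppose that $j+p\le M$ and $R_j\le2R_{j+p}$. Since $F(\Omega_{j+p})\subset\Omega_j$, the Schwarz lemma and Koebe give $|F-w|\le CR_{j+p}$ on the disk of radius $R_{j+p}/2$ about $w$. So $F$ is injective on the disk of radius $cR_{j+p}$ about $w$. This disk cannot contain both $z$ and $z'$. Hence $R_{j+p}\le C_1R_M$ for a constant $C_1\ge1$.

Now let $j\ge N$ be least with $R_j\le C_1R_M$. By the previous paragraph, before the time $j$ the distance to the boundary is at least halved every $p$ steps. Thus
\begin{equation}\label{eq:halving}
 R_N\ge2^{(j-N)/p-2}R_M.
\end{equation}

On the other hand, by Lemma \ref{lem:rot}(a), points with $Y_n\ge1+T$ stay in $\Omega_N$ for $Tp$ steps, so they lie in $\Omega_M$. Comparing Green functions, we get $0\le y_N-y_M\le(1+T)/p$. Hence $\rho_N\ge c\rho_M$ on the circle $\{y_M=\min(4(1+T)/p,1)\}$. (At the height $1$, this follows from Koebe and $\sum\delta_i<\infty$.) That circle is at $d_M$-distance at most $\log(aT)+C$ from $w$. By Koebe, $R_N\le C(aT)^CR_M$. With \eqref{eq:halving}, we obtain
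\begin{equation}\label{eq:early}
 j-N\le Cp\log(2aT).
\end{equation}

Next we show that $M-j\le Cq$. We may assume that $j+2q\le M$. By Lemma \ref{lem:rot}, for any $\xi,\xi'\in\Gamma$ there is $k<q$ such that $f^k(\xi)$ is at bounded $d_M$-distance from $\xi'$, and $f^k$ distorts $\rho_M$ boundedly at $\xi$. Take $\xi'=w$, where $\rho_j\ge c\rho_M$. By \eqref{eq:mono} and Koebe,
\[
 \rho_{j+q}(\xi)\ge\rho_j(f^k(\xi))\,|(f^k)'(\xi)|\ge c\rho_M(\xi)\qquad(\xi\in\Gamma).
\]

The derivative $d\zeta_{j+q}/d\zeta_M$ has no zeros and tends to $1$ at the origin. So its modulus is at most $1$ at some $\xi_0\in\Gamma$. At this point the last inequality gives $y_{j+q}(\xi_0)\le C/q$. Now take $\xi'=\xi_0$. By \eqref{eq:mono} and Harnack's inequality,
\[
 y_{j+2q}(\xi)\le y_{j+q}(f^k(\xi))\le C/q\qquad(\xi\in\Gamma).
\]
Averaging over $\Gamma$, we get $\sum_{j+2q\le i<M}\delta_i\le C/q$. Each term exceeds $\epsilon_0q^{-2}$, so $M-j\le Cq$.

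Together with \eqref{eq:early}, this gives $T\le Ca+C\log(2aT)$. Hence $T\le Ca$, as required.

{\bfseries (Lower bound for $\delta_N$)} Now put $q=q_n$, and let $N_n\le N\le N_n+q$, so that $N\le Cq$. We claim that
\begin{equation}\label{eq:delta}
 \text{if }\delta_N\le\epsilon_0q^{-2},\text{ then }\delta_N\ge cN^{-2}.
\end{equation}
Apply Lemma \ref{lem:rot} a bounded number of times. It shows that $f^N$ is injective and distorts $\rho_N$ boundedly on an annulus $A=\{C\sqrt{\delta_N}<y_N<1\}$, and that $f^N(A)$ contains an annulus $\{C'\sqrt{\delta_N}<y_N<1/2\}$.

By Koebe, the harmonic function $\log|4\phi_N'(0)\phi_N^{-1}(\xi)/\xi|$ is nonnegative on $\bD$, and it equals $\log4$ at $0$. So it is at most $2\log4$ on at least half of each circle $\{|\xi|=s\}$. For large $n$ we have $1/\phi_N'(0)\le2h'(0)$. Hence at least half of each level circle of $y_N$ lies in $\bD_{R_0}$.

It follows that $W=A\cap f^{-N}(\bD_{R_0})$ satisfies $\Area_N(W)\ge c/\sqrt{\delta_N}$. By Lemma \ref{lem:area} with $I=\{N\}$, we also have $\Area_N(W)\le CN$. This proves \eqref{eq:delta}. Taking $N=N_n$, we get $N_n\ge cq_n$.

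{\bfseries (Lower bound for $v_n$)} Put $N=N_n$, $M=N+q$ and $F=f^q$. By \eqref{eq:delta}, $\delta_{M-1}\ge cq^{-2}$. So Lemma \ref{lem:pair} gives $z\ne z'$ in $\Omega_M$ with $F(z)=F(z')$, $d_M(z,z')\le C$ and $y_M(z)\ge c/q$. One of these points has $Y_n<1$. Move from it toward $0$ along the geodesic of $\Omega_M$. Since $y_N\ge y_M$, we reach a point $w$ with $Y_n(w)=2$ within bounded distance.

By Lemma \ref{lem:rot}, $\Omega_M$ contains $\{Y_n\ge1/2\}$, and $d_N(w,F(w))\le C$. In particular, $R=\dist(w,\partial\Omega_M)$ is comparable to $\dist(w,\partial\Omega_N)$. Let $\psi:\bD\to\Omega_M$ be conformal with $\psi(0)=w$. As $n$ varies, the functions
\[
 \frac{\psi-w}R\qquad\text{and}\qquad\frac{F\circ\psi-w}R
\]
are locally uniformly bounded on $\bD$, by Koebe and because $F(\Omega_M)\subset\Omega_N$. Every limit of the first family is univalent. On a fixed neighborhood of $0$, the two functions differ by at most $Cv_n(1)$.

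If $v_n(1)\to0$ along a subsequence, then along a further subsequence both functions converge to the same univalent map. Then $F\circ\psi$ is eventually injective on any given compact subset of $\bD$. This is impossible, since $F(z)=F(z')$ and both points are at bounded $d_M$-distance from $w$. Hence $v_n(1)\ge c$ for all large $n$.
\end{proof}

\end{document}
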